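\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Rhomb}{Rhomb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hal}{hal}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\title{Neighborly point sets have the fewest halving partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a set of $2s$ points in general position in $\R^d$, a \emph{halving partition} is a partition into two sets of $s$ points that a hyperplane separates. We prove that there are always at least
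\[
\sum_{j=1}^{d}\binom{s-1}{\lfloor j/2\rfloor}\binom{s-1}{\lfloor (j-1)/2\rfloor}
\]
halving partitions, and that the vertex set of every neighborly polytope attains this number. Equivalently, neighborly sets maximize the number of $(\le k)$-sets for $k=s-1$. This determines the minimum for all $s$ and $d$; earlier results cover $d\le 3$ and $2s\le d+4$. The proof expresses the excess over the bound as the Euler characteristic of a sheaf on a rhomboid complex, truncated by depth. We follow the cohomology of this sheaf along a zigzag of overlays, and use squaring in characteristic two to show that it lies in a single degree.
\end{abstract}

\section{Introduction}\label{sec:intro}

Consider a set $A$ of $n=2s$ points in $\R^d$, no $d+1$ of them on a hyperplane. A \emph{halving partition} of $A$ is an unordered partition into two sets of size $s$ that are strictly separated by a hyperplane. Finding the largest possible number of halving partitions is the central case of the $k$-set problem. This paper is about the smallest possible number.

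If $A$ lies on the moment curve $t\mapsto(t,\dots,t^d)$, then a partition is separable exactly when it changes parts at most $d$ times along the curve. Counting these partitions by their number $j$ of changes, we find that $A$ has
\[
\beta(n,d):=\sum_{j=1}^{d}\binom{s-1}{\lfloor j/2\rfloor}\binom{s-1}{\lfloor (j-1)/2\rfloor}
\]
halving partitions. For example, $\beta(n,2)=s$ and $\beta(n,3)=s^2-s+1$. We show that no point set has fewer. Recall that $A$ is \emph{neighborly} if every subset of at most $\lfloor d/2\rfloor$ points spans a face of its convex hull.

\begin{theorem}\label{thm:main}
Let $n\ge d+2$ be even. Every set of $n$ points in general position in $\R^d$ has at least $\beta(n,d)$ halving partitions. Equality holds for every neighborly set.
\end{theorem}

\subsection{Motivation and prior work}

A \emph{$(\le k)$-set} of $A$ is a subset of at most $k$ points that a hyperplane cuts off. Alon and Gy\H{o}ri~\cite{AG} and Peck~\cite{Peck} proved that in the plane, convex position maximizes the number of $(\le k)$-sets for every $k<n/2$. Eckhoff~\cite{Eckhoff}, Linhart~\cite{Linhart} and Welzl~\cite{Welzl} conjectured, in somewhat different forms, that neighborly sets play this role in every dimension. The total number of separable subsets depends only on $n$ and $d$. So for the last value $k=n/2-1$ of the planar range, the question is whether neighborly sets minimize the number of halving partitions. We note that the formulation of the conjecture in~\cite{SW1}, which treats faces of all dimensions at once, stops at $k=\lfloor(n-d-2)/2\rfloor$.

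Clarkson and Shor~\cite{CS} bound the number of $(\le k)$-sets up to a factor depending on $d$. For the related count of $(\le k)$-facets, Wagner~\cite{Wagner} obtains the conjectured bound up to a factor of $4$. Such bounds carry no information about halving partitions, since the halving partitions are a lower order term in the total count.

Exact results are known when the dimension or the codimension is small. The case $d=3$ of Theorem~\ref{thm:main} follows from Welzl's bound on $(\le k)$-facets~\cite{Welzl} and the linear relations of~\cite{AAHSW}. That bound is already equivalent to the Generalized Lower Bound Theorem for polytopes with few vertices; see also~\cite{ShW}. The cases $n\le d+4$ can be deduced from the work of Streltsova and Wagner~\cite{SW1} on the $g$-matrix. We are not aware of an exact result for any fixed $d\ge4$ and all $n$.

Our approach is related to the work of Corbet, Kerber, Lesnick and Osang on the multicover bifiltration~\cite{CKLO}. They filter the rhomboid tiling of Edelsbrunner and Osang~\cite{EO} by depth. To compare two complexes of which neither contains the other, they overlay them, and so obtain a zigzag of inclusions. We also truncate a rhomboid complex by depth, and a similar zigzag appears in our proof. In~\cite{CKLO}, the overlaid complexes belong to one point set at consecutive depths. Here they belong to two point sets that differ by one step of a continuous motion.

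The remaining ingredients have the following sources. Counting $k$-sets by continuous motion is the method of~\cite{AAHSW,SW1,SW2}, and McMullen~\cite{McMullen} proved the hard Lefschetz theorem for simple polytopes by following such a motion. At depth zero, our sheaf is a variant of the complexes of exterior powers from toric geometry~\cite{Danilov}. The idea of proving vanishing by expanding a square in characteristic two is the \emph{anisotropy} method of Papadakis and Petrotou~\cite{PP}, developed further in~\cite{APP,KX} and, with parameters on the moment curve, in~\cite{AHKKS}. Polynomials with one parameter per point also drive the recent proof of the Harary--Hill conjecture~\cite{OAI} and its version in characteristic two~\cite{SS}. We do not use any theorem from the papers on Lefschetz properties or crossing numbers.

\subsection{Contributions}

We prove Theorem~\ref{thm:main} in its Gale dual form, which is a sharp upper bound on the number of chambers of depth $n/2$ in an arrangement of $n$ hemispheres (Theorem~\ref{thm:dual}). The proof has two parts.

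In Section~\ref{sec:sheaf}, we construct a sheaf on the rhomboids of depth at most $k$. An overlay argument shows that its cohomology changes only when a chamber of one particular depth appears or disappears, and then only in two adjacent degrees. The Euler characteristic therefore measures the slack in the desired inequality.

In Section~\ref{sec:square}, we show that the cohomology in the lower of the two degrees vanishes. For a single polytope, the anisotropy method works in the face ring. At positive depth our classes are not elements of a face ring, and we work with a sheaf of simplicial rings instead. The main point is that the square of a class splits into independent contributions, one for each chamber.

As a consequence, we find the exact minimum number of regions in the order-$(n/2)$ Voronoi diagram of $n$ sites in $\R^d$ (Corollary~\ref{cor:voronoi}). We do not settle the case of odd $n$, or the question about $(\le k)$-sets for smaller $k$.

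\section{Background}\label{sec:background}

\subsection{Rhomboids}

For a sign vector $F\in\{+,0,-\}^n$, let $F_+$, $F_0$ and $F_-$ be the sets of indices with the respective sign. The \emph{depth} of $F$ is $|F_-|$. We write $F\le G$ if $F_+\subseteq G_+$ and $F_-\subseteq G_-$, and $F\lessdot G$ if moreover $|F_0|=|G_0|+1$.

A \emph{configuration} $V$ in $\R^{m+1}$ is a list of $n\ge m+1$ vectors, any $m+1$ of which are linearly independent. Let $\Rhomb(V)$ be the set of sign vectors that nonzero linear forms take on $V$. These are the faces of an arrangement of hemispheres, which is a regular cell decomposition of $S^m$ with $\dim F=m-|F_0|$. We use this formula to define $\dim F$ for every sign vector. Dually, $F$ encodes the combinatorial rhomboid $\{F_-\cup Z\mid Z\subseteq F_0\}$, as in~\cite{EO,CKLO}. By general position, $\Rhomb(V)$ is \emph{upward closed}: if it contains $F$, it contains every $G\ge F$.

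A \emph{chamber} is a face with $F_0=\emptyset$. For even $n$, let $\hal(V)$ be the number of chambers of depth $n/2$. If $V$ consists of the vectors $(1,p)$ for $p\in A$, then $\hal(V)$ is twice the number of halving partitions of $A$.

\subsection{Gale duality}\label{sec:gale}

Let $V$ be a configuration of $n\ge d+2$ vectors in $\R^{d+1}$. Its \emph{Gale dual} $V^*$ is a configuration in $\R^{m+1}$, with $m=n-d-2$, whose faces are the sign vectors of the nontrivial linear dependencies of $V$. Let $G$ be a sign vector without zeros. By Gordan's theorem, $G$ is not a chamber of $V$ if and only if $V^*$ has a face $F\le G$, that is, if and only if $G$ is a chamber of $V^*$. Hence
\begin{equation}\label{eq:gale}
\hal(V)+\hal(V^*)=\binom{n}{n/2}.
\end{equation}

A configuration of $n\ge m+2$ vectors in $\R^{m+1}$ is \emph{coneighborly} if all its faces have depth at least $\lfloor(n-m)/2\rfloor$. Every affine dependency of a neighborly set in $\R^d$ has at least $\lfloor d/2\rfloor+1$ negative coefficients. So the Gale dual of a neighborly set is coneighborly. In particular, coneighborly configurations exist for all $n\ge m+2$.

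\subsection{Mutations}\label{sec:mutations}

We use the following description of a generic motion~\cite[Section 3]{SW2}. Let $m\ge1$ and $n\ge m+2$. Any two configurations of $n$ vectors in $\R^{m+1}$ are joined by a finite sequence of \emph{mutations}. A mutation from $V$ to $V'$ is described by a sign vector $W$ with $|W_0|=m+1$, and by simplicial chambers $\sigma>W$ of $V$ and $\tau>W$ of $V'$ that are opposite on $W_0$. The faces of $\sigma$ are the $F$ with $W<F\le\sigma$, and likewise for $\tau$. One obtains $\Rhomb(V')$ from $\Rhomb(V)$ by removing the faces of $\pm\sigma$ and adding the faces of $\pm\tau$.

\subsection{Sheaves}\label{sec:sheaves}

All vector spaces below have characteristic two. A \emph{sheaf} $\cF$ on an upward closed set $\Pi$ of sign vectors is a functor on this poset. We denote each of its maps $\cF(F)\to\cF(G)$, for $F\le G$, by $\rho$. Its cochain complex is
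\[
C^j(\Pi;\cF)=\bigoplus_{F\in\Pi,\ \dim F=j}\cF(F),\qquad (\delta y)_G=\sum_{F\lessdot G}\rho(y_F).
\]
For a complex of sheaves we take the total complex, with homological degree $i$ counted as degree $-i$. If $\Pi=\Rhomb(V)$, we write $C(V;\cF)$ and $H^j(V;\cF)$. In this case we have the cellular cochain complex of a finite regular cell complex, which computes the derived limit of $\cF$, naturally in $\cF$~\cite{Curry}.

We need two standard facts about simplicial objects. Let $N$ denote normalized chains, and let $\Gamma$ be the inverse of $N$ under the Dold--Kan correspondence.

\begin{enumerate}
\item[(S1)] Let $E=[E_1\to E_0]$ be a surjection of vector spaces with kernel $U$, regarded as a chain complex. Then $N\Sym^i(\Gamma E)$ is zero above degree $i$ and exact below degree $i$. The shuffle product identifies its cycles of degree $i$ with $\Lambda^iU$, naturally in $E$. This is the d\'ecalage isomorphism~\cite[Chapter I]{Illusie}.
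\item[(S2)] Let $\cA$ be a sheaf of simplicial commutative $\F_2$-algebras on $\Rhomb(V)$. Then $H^0(V;N\cA)$ is a commutative ring, which receives a ring map from the global sections of $\cA$ in simplicial degree $0$. Multiplication by such a section, and squaring, are induced by the corresponding additive endomorphisms of $\cA$.
\end{enumerate}
To see (S2), recall that $H^0$ of the derived limit is $\pi_0$ of the homotopy limit~\cite[Chapter XI]{BK}. The homotopy limit is a simplicial set of natural maps into $\cA$, so it is a simplicial ring under pointwise operations.

\section{A sheaf on the rhomboid complex}\label{sec:sheaf}

Fix $m\ge1$, $n\ge m+2$ and $k\ge0$, and put
\[
a=\lceil m/2\rceil,\qquad b=\lfloor m/2\rfloor,\qquad \K=\F_2(t_1,\dots,t_n).
\]
For $Z\subseteq[n]$, let $t_Z=\prod_{i\in Z}t_i$ and $p_Z=\prod_{i\in Z}(z+t_i)$. Let $P_j\subset\K[z]$ be the space of polynomials of degree at most $j$, with $P_j=0$ for $j<0$. To a sign vector $F$ we attach the integers
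\[
c(F)=k-|F_-|,\qquad r(F)=c(F)+\dim F=k+m-|F_-\cup F_0|.
\]
We define $\cS(F)=0$ if $F$ has depth greater than $k$, and otherwise
\[
\cS(F)=\Sym^b\bigl(P_{c(F)}^{\,*}\bigr)\otimes\Lambda^aP_{r(F)}.
\]
For $F\le G$, the map $\rho$ is induced by multiplication by $p_{F_0\cap G_-}$ from $P_{c(G)}$ to $P_{c(F)}$, and by multiplication by $p_{F_0\cap G_+}$ from $P_{r(F)}$ to $P_{r(G)}$. This makes $\cS$ a sheaf on the set of all sign vectors.

\begin{theorem}\label{thm:vanishing}
If $2k<n-m$, then $H^j(V;\cS)=0$ for all $j\ne a$ and every configuration $V$ of $n$ vectors in $\R^{m+1}$.
\end{theorem}

We prove this by induction along mutations. The step requires one algebraic input, whose proof we postpone to Section~\ref{sec:square}. Call a sign vector $F$ \emph{critical} if it has depth $k$ and $|F_0|=b+1$. A critical sign vector has dimension $a-1$.

\begin{proposition}\label{prop:square}
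There are nonzero linear forms $\psi_F$ on $\cS(F)$, one for each critical $F$, with the following properties. For $T\subseteq[n]$ of size $k+b+1$ and a cochain $\eta$ of degree $a-1$, let $\psi_T(\eta)$ be the sum of $\psi_F(\eta_F)$ over all critical $F$ with $F_-\cup F_0=T$. Then:
\begin{enumerate}
\item $\psi_T(\delta y)=0$ for every sign vector $G$ of dimension $a-2$ and every $y\in\cS(G)$.
\item $\psi_T(\eta)=0$ for every configuration $V$ and every cocycle $\eta\in C^{a-1}(V;\cS)$.
\end{enumerate}
\end{proposition}

\subsection{Overlaying two complexes}

Consider a mutation from $V$ to $V'$, with the notation of Section~\ref{sec:mutations}. Neither rhomboid complex contains the other, so we form their \emph{overlay}
\[
\Pi=\Rhomb(V)\cup\Rhomb(V')\cup\{W,-W\}.
\]
Every $F>W$ lies above a vertex of $\sigma$ or of $\tau$, so $\Pi$ is upward closed. We obtain a zigzag of inclusions of cochain complexes
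\begin{equation}\label{eq:zigzag}
C(V;\cS)\hookrightarrow C(\Pi;\cS)\hookleftarrow C(V';\cS).
\end{equation}
The cokernel of the left map is $Q(\tau)\oplus Q(-\tau)$, where
\[
Q(\tau)=\bigoplus_{W\le F\le\tau}\cS(F).
\]
The cokernel of the right map is $Q(\sigma)\oplus Q(-\sigma)$. We call $\tau$ \emph{active} if $\tau$ has depth $k+b+1$ and $W$ has depth at most $k$. These definitions, and the next lemma, apply equally to $\sigma$, and to $-\tau$ and $-\sigma$ with $-W$ in place of $W$.

\begin{lemma}\label{lem:local}
If $\tau$ is active, then the cohomology of $Q(\tau)$ is one-dimensional and lies in degree $a-1$. Otherwise, $Q(\tau)$ is exact.
\end{lemma}

\begin{proof}
If $c=c(W)$ is negative, then $Q(\tau)=0$, so let $c\ge0$. Put $I=W_0\cap\tau_+$ and $J=W_0\cap\tau_-$, so that $|I|+|J|=a+b+1$. A sign vector between $W$ and $\tau$ is given by the subsets $I'\subseteq I$ and $J'\subseteq J$ on which it is nonzero. Its dimension is $|I'|+|J'|-1$. Up to this shift by one, $Q(\tau)$ is the tensor product of the complexes
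\[
\bigoplus_{I'\subseteq I}\Lambda^aP_{c-1+|I'|}
\qquad\text{and}\qquad
\bigoplus_{J'\subseteq J,\ |J'|\le c}\Sym^b\bigl(P_{c-|J'|}^{\,*}\bigr).
\]

For the first complex, identify $P_{c-1+|I'|}$ with the polynomials in $P_{c-1+|I|}$ that vanish at $t_i$ for all $i\in I\setminus I'$. This space is the direct sum of $p_IP_{c-1}$ and the lines spanned by $p_{I\setminus\{i\}}$ for $i\in I'$. In the resulting basis of exterior monomials, a monomial that omits some $p_{I\setminus\{i\}}$ spans an exact summand. Hence the cohomology is $\Lambda^q\K^c$ in degree $|I|$, where $q=a-|I|$. It vanishes unless $0\le q\le c$.

For the second complex, evaluation at the $t_j$ with $j\in J$ defines hyperplanes $H_j$ in general position in the projective space $\mathbb P^c$ of $P_c$. The complex of coherent sheaves
\[
\mathcal O(b)\to\bigoplus_j\mathcal O_{H_j}(b)\to\bigoplus_{j<j'}\mathcal O_{H_j\cap H_{j'}}(b)\to\cdots
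\]
resolves $\mathcal O(b-|J|)=\mathcal O(-1-q)$. Its terms have no higher cohomology, and its complex of global sections is our second complex. So the cohomology is $H^*(\mathbb P^c,\mathcal O(-1-q))$. This is zero for $0\le q<c$, and is one-dimensional in degree $c$ for $q=c$.

Thus $Q(\tau)$ has cohomology only if $q=c$, and then it is one-dimensional in degree $|I|+c-1=a-1$. Finally, $q=c$ is equivalent to $|J|=b+1+c$, which says that $\tau$ has depth $k+b+1$.
\end{proof}

\subsection{Vanishing of cohomology}\label{sec:vanishing}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
We first show that the claim passes from $V$ to a mutation $V'$. For $j\notin\{a-1,a\}$, both maps in~\eqref{eq:zigzag} are isomorphisms on $H^j$, by Lemma~\ref{lem:local}. In degree $a-1$, consider the maps
\[
H^{a-1}(V';\cS)\to H^{a-1}(\Pi;\cS)\to H^{a-1}(Q(\tau))\oplus H^{a-1}(Q(-\tau)).
\]
The first is injective because $H^{a-2}(Q(\pm\sigma))=0$. The second is injective because $H^{a-1}(V;\cS)=0$. Their composition restricts a cocycle to the faces of $\pm\tau$.

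Let $\eta\in C^{a-1}(V';\cS)$ be a cocycle, suppose that $\tau$ is active, and put $T=\tau_-$. Every critical $F$ with $F_-\cup F_0=T$ satisfies $F\le\tau$. At least one such $F$ lies above $W$, because $W$ has depth at most $k$. So $\psi_T$ is a nonzero linear form on $Q(\tau)$ in degree $a-1$. It vanishes on coboundaries, by part~1 of Proposition~\ref{prop:square}. Moreover, $Q(\tau)$ is zero in degree $a$, since a face of $\tau$ of that dimension has depth greater than $k$. Therefore $\psi_T$ induces a nonzero, hence injective, form on the line $H^{a-1}(Q(\tau))$. By part~2, $\psi_T(\eta)=0$, so $\eta$ restricts to the zero class of $Q(\tau)$. The same holds for $-\tau$, and we conclude that $H^{a-1}(V';\cS)=0$.

It remains to prove the claim for one configuration. Let $V_0$ be coneighborly. If $k<\lfloor(n-m)/2\rfloor$, then $C(V_0;\cS)=0$. In particular, the theorem holds for $k=0$. In the remaining case, $k\ge1$ and $V_0$ has no face of depth less than $k$. For each $k$-element set $U\subseteq[n]$, the faces of $V_0$ with $F_-=U$ then correspond bijectively to the faces of depth $0$ of $V_0\setminus U$. Hence
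\begin{equation}\label{eq:split}
C(V_0;\cS)=\bigoplus_{|U|=k}C(V_0\setminus U;\cS_0),
\end{equation}
where $\cS_0$ is the sheaf for $k=0$, with scalars extended to $\K$. Each $V_0\setminus U$ has $n-k\ge m+2$ vectors, so the case $k=0$ applies to each summand.
\end{proof}

\subsection{Counting chambers}

\begin{theorem}\label{thm:dual}
Let $m\ge0$ and let $n\ge m+2$ be even. If $V$ and $V_0$ are configurations of $n$ vectors in $\R^{m+1}$ and $V_0$ is coneighborly, then $\hal(V)\le\hal(V_0)$.
\end{theorem}

\begin{proof}
For $m=0$ there are only two chambers, and $\hal(V_0)=2$. Let $m\ge1$ and choose $k=n/2-b-1$, so that $0\le 2k<n-m$. Let $h(V)$ be $(-1)^a$ times the Euler characteristic of $C(V;\cS)$. By Theorem~\ref{thm:vanishing}, $h(V)=\dim H^a(V;\cS)\ge0$. We will show that
\begin{equation}\label{eq:count}
\hal(V)+2h(V)=\hal(V_0).
\end{equation}

Consider a mutation, and let $\act(\tau)$ be the number of active chambers among $\pm\tau$. By~\eqref{eq:zigzag} and Lemma~\ref{lem:local},
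\begin{equation}\label{eq:euler}
h(V')-h(V)=\act(\sigma)-\act(\tau).
\end{equation}
Let $I$ and $J$ be as in the proof of the lemma. An active chamber has depth $n/2$. If $\tau$ has this depth, then $\tau$ is active exactly when $|J|\ge b+1$, and $-\tau$ is active exactly when $|I|\ge b+1$. Recall that $|I|+|J|$ is $2b+1$ or $2b+2$. So if $|I|\ne|J|$, the number of chambers of depth $n/2$ among $\pm\tau$ is $2\act(\tau)$, and similarly for $\sigma$. If $|I|=|J|$, then $\sigma$ and $\tau$ have equal depth, and neither $\hal$ nor $h$ changes. In both cases, $\hal+2h$ is invariant.

It remains to check that $h(V_0)=0$. If $m$ is even, then $k<(n-m)/2$ and $C(V_0;\cS)=0$. If $m$ is odd, then $k=\lfloor(n-m)/2\rfloor$, and we use~\eqref{eq:split}. For the sheaf $\cS_0$ and odd $m$, an active chamber has $|J|=b+1=|I|$. So the right side of~\eqref{eq:euler}, which holds for every $k$, is always zero. Each summand of~\eqref{eq:split} therefore has the Euler characteristic of a coneighborly configuration, which is zero.
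\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:dual} to the Gale duals of the given set and of any neighborly set. By~\eqref{eq:gale}, the neighborly set has at most as many halving partitions as the given one. Points on the moment curve are neighborly and have $\beta(n,d)$ halving partitions.
\end{proof}

\begin{remark}
In terms of the $g$-matrix of~\cite{SW2}, equation~\eqref{eq:euler} and Theorem~\ref{thm:vanishing} give
\[
\sum_{c\ge0}g_{a-c,\,k-c}(V_0\to V)\ge0\qquad\text{for }k<\lfloor(n-m)/2\rfloor.
\]
For $k=0$ and even $m$, this is the middle inequality of the Generalized Lower Bound Theorem.
\end{remark}

\subsection{Size of the middle slice}

The vertices of depth $s$ in the rhomboid tiling of a set of sites correspond to the regions of its order-$s$ Voronoi diagram~\cite{EO}. These in turn correspond to the $s$-element sets of sites that can be cut out by a ball.

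\begin{corollary}\label{cor:voronoi}
Let $A$ be a set of $n=2s\ge d+3$ sites in $\R^d$, with no $d+1$ on a hyperplane and no $d+2$ on a sphere. The order-$s$ Voronoi diagram of $A$ has at least $\beta(n,d)+\beta(n,d+1)$ regions, and this bound is attained.
\end{corollary}

\begin{proof}
Lift $A$ to the paraboloid in $\R^{d+1}$. The regions correspond to the $s$-element sets that lie below a non-vertical hyperplane. Each halving partition of the lifted set yields at least one such set. It yields two exactly when a vertical hyperplane realizes it, that is, when it is a halving partition of $A$. The bound follows by applying Theorem~\ref{thm:main} twice.

For equality, take sites on the moment curve with positive parameters. The $(d+1)$-st derivative of $\sum_{i=1}^dt^{2i}$ is positive for $t>0$. By Rolle's theorem, a sphere meets this part of the curve at most $d+1$ times. So the lifted set has at most $\beta(n,d+1)$ halving partitions.
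\end{proof}

\section{Squaring cohomology classes}\label{sec:square}

We now prove Proposition~\ref{prop:square}. The idea is to turn $\eta$ into a class $\alpha$ in a ring, with $u\alpha=0$ for a certain element $u$. Then every multiple of $u\alpha^2$ has integral zero. For a suitable multiple, we expand the integral in the basis $(t_T)_{T\subseteq[n]}$ of $\K$ over its subfield of squares. The coefficient of $t_T$ turns out to be $\psi_T(\eta)^2$.

\subsection{A sheaf of simplicial rings}

We work on the set $\Pi^\circ$ of sign vectors with $c(F)<0$ or $r(F)\ge0$. This set is upward closed and contains every $\Rhomb(V)$, and $\cS$ vanishes outside it.

If $c(F)<0$, let $\cA(F)$ be the zero ring. Otherwise write $c=c(F)$ and $r=r(F)$, and consider the complex
\[
E(F)=\bigl[P_{r+1}\to\K u\oplus\K v\bigr],\qquad \theta\mapsto\theta_{r+1}\,u+\theta(0)\,v,
\]
where $\theta_{r+1}$ is the coefficient of $z^{r+1}$. For $F\le G$ with $Z=F_0\cap G_+$, we map $E(F)$ to $E(G)$ by $\theta\mapsto p_Z\theta$, $u\mapsto u$ and $v\mapsto t_Zv$. Define
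\[
\cA(F)=\Sym(P_c^*)\otimes\Sym(\Gamma E(F)),
\]
with the maps on $P_c^*$ as before. Let $\cA_{i,j}$ be the part of degree $i$ in $E$ and degree $j$ in $P_c^*$.

The differential of $E(F)$ is surjective with kernel $zP_{r-1}\cong P_{r-1}$. By (S1), the only homology of $N\cA_{i,j}(F)$ is its space of cycles of top degree $i$, which is
\[
\Sym^j(P_c^*)\otimes\Lambda^iP_{r-1}.
\]
Let $\cS'$ be this sheaf of cycles for $(i,j)=(a-1,b)$. Then
\[
H^{a-1}(V;\cS')=H^0(V;N\cA_{a-1,b}).
\]

\begin{lemma}\label{lem:connecting}
There is a surjection of sheaves $\kappa\colon\cS\to\cS'$ such that $u\cdot\kappa(\eta)=0$ in $H^0(V;N\cA)$ for every $\eta\in H^{a-1}(V;\cS)$.
\end{lemma}

\begin{proof}
Multiplication by the global section $u$ gives an exact sequence
\[
0\to N\cA_{a-1,b}\xrightarrow{\ u\ }N\cA_{a,b}\to N(\cA/u\cA)_{a,b}\to0.
\]
The ring $\cA/u\cA$ is built in the same way from $E/\K u$, whose differential is surjective with kernel $zP_r\cong P_r$. By (S1), the third complex has only the homology sheaf $\cS$, in degree $a$. The first has only $\cS'$, in degree $a-1$. The connecting morphism is therefore a map of sheaves $\kappa\colon\cS\to\cS'$. It is surjective because the middle complex is exact in degree $a-1$. The last claim is exactness of the long cohomology sequence.
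\end{proof}

We will need one more global section. Let $\ev_0\in P_c^*$ be evaluation at $0$, and put
\[
\gamma_F=
\begin{cases}
t_{F_-}\ev_0&\text{if $m$ is odd},\\
v/t_{F_-\cup F_0}&\text{if $m$ is even}.
\end{cases}
\]
These elements are compatible with the maps $\rho$. For either parity, $y\mapsto y^2u\gamma$ is an additive map of simplicial sheaves from $\cA_{a-1,b}$ to $\cA_{m,m}$.

\subsection{The integral}

Let $G$ be a sign vector without zeros and with $c=c(G)\ge0$. The cycles of degree $m$ in $N\cA_{m,m}(G)$ form the space $\Sym^m(P_c^*)\otimes\Lambda^mP_{c+m-1}$. For $\omega=\theta_1\wedge\dots\wedge\theta_m$, the quotient
\[
\bar\omega=\det\bigl(\theta_i(z_j)\bigr)\Big/\prod_{i<j}(z_i+z_j)
\]
is a symmetric polynomial of degree at most $c$ in each of $z_1,\dots,z_m$. It is thus a symmetric tensor in $P_c^{\otimes m}$, and pairs with $\Sym^m(P_c^*)$. We set $\tr_G(f\otimes\omega)=\langle f,\bar\omega\rangle$. If $c(G)<0$, we set $\tr_G=0$.

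\begin{lemma}\label{lem:integral}
There are linear forms $\varphi_F$ on $N_{\dim F}\cA_{m,m}(F)$, for $F\in\Pi^\circ$, such that:
\begin{enumerate}
\item If $F_0=\emptyset$, then $\varphi_F$ extends $\tr_F$.
\item If $F_0\neq\emptyset$, then $\varphi_F\,\partial=\sum_{G\gtrdot F}\varphi_G\,\rho$.
\item The form $\varphi_F$ depends only on $m$, $c(F)$ and $F_0$, and is defined over $\F_2(t_i:i\in F_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|F_0|$. In the monomial bases, the complex $N\cA_{m,m}(F)$ is defined over $\F_2$. This complex, and its maps to the $G\gtrdot F$, depend only on $m$, $c(F)$ and $F_0$, and the maps are defined over $\F_2(t_i:i\in F_0)$. So we can make each choice below over that field, once for each pair $(c(F),F_0)$. This gives part~3.

For $F_0=\emptyset$, choose any extension of $\tr_F$. For $F_0\ne\emptyset$, a form $\varphi_F$ as in part~2 exists provided that $\Phi=\sum_{G\gtrdot F}\varphi_G\rho$ vanishes on the cycles of degree $\dim F+1$.

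Suppose that $F_0=\{i\}$ and $c=c(F)\ge0$. These cycles form the space $\Sym^m(P_c^*)\otimes\Lambda^mP_{c+m-2}$, which is zero if $c=0$. If $c>0$, both terms of $\Phi$ send $f\otimes\omega$ to
\[
\Bigl\langle f,\ \bar\omega\prod_{j=1}^m(z_j+t_i)\Bigr\rangle.
\]
Indeed, on the positive side each factor of $\omega$ is multiplied by $z+t_i$, and on the negative side $f$ is composed with this multiplication. So the two terms cancel.

Suppose that $|F_0|\ge2$. Then $\dim F+1<m$, so every cycle of this degree is a boundary. By induction, $\Phi\partial=\sum_{G\gtrdot F}\sum_{H\gtrdot G}\varphi_H\rho$. This is zero, since each $H$ occurs twice.
\end{proof}

By part~2, the form $y\mapsto\sum_F\varphi_F(y_F)$ on $C^0(V;N\cA_{m,m})$ vanishes on coboundaries. It induces a linear map
\[
\textstyle\int\colon H^0(V;N\cA_{m,m})\to\K .
\]

\subsection{Expanding the square}

Let $F\in\Pi^\circ$ have dimension $a-1$, so that $|F_0|=b+1$. For $y\in\cS'(F)$, there are unique elements $\psi_{F,T}(y)\in\K$ with
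\begin{equation}\label{eq:local}
\varphi_F(y^2u\gamma)=\sum_{T\subseteq[n]}t_T\,\psi_{F,T}(y)^2 .
\end{equation}
Since squaring is additive, each $\psi_{F,T}$ is $\K$-linear.

\begin{lemma}\label{lem:expand}
\mbox{}
\begin{enumerate}
\item $\psi_{F,T}=0$ unless $F_-\subseteq T\subseteq F_-\cup F_0$.
\item If $G\in\Pi^\circ$ has dimension $a-2$ and $y\in\cS'(G)$, then $\sum_{F\gtrdot G}\psi_{F,T}(\rho y)=0$.
\item For every cocycle $\alpha\in C^{a-1}(V;\cS')$,
\[
\int\alpha^2u\gamma=\sum_{T\subseteq[n]}t_T\Bigl(\sum_F\psi_{F,T}(\alpha_F)\Bigr)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\cS'(F)$ has a basis defined over $\F_2$. For $y$ in this basis, the definition of $\gamma$ and part~3 of Lemma~\ref{lem:integral} show that the left side of~\eqref{eq:local} lies in $t_{F_-}^{\pm1}\cdot\F_2(t_i:i\in F_0)$. This proves part~1.

If $y\in\cS'(G)$, then $y^2u\gamma$ is a cycle. By part~2 of Lemma~\ref{lem:integral}, the sum of $\varphi_F((\rho y)^2u\gamma)$ over $F\gtrdot G$ is zero. Taking the coefficient of $t_T$ gives part~2.

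By (S2), the class $\alpha^2u\gamma$ is represented by the cochain $(\alpha_F^2u\gamma)_F$. Summing~\eqref{eq:local} over $F$ gives part~3.
\end{proof}

To show that the relevant forms are nonzero, it is enough to evaluate one integral on a simplex. For $R\subseteq[n]$, write $\Delta_R=\prod(t_i+t_j)$, the product taken over all $i<j$ in $R$.

\begin{lemma}\label{lem:nonzero}
If $F$ is critical and $T=F_-\cup F_0$, then $\psi_{F,T}\ne0$.
\end{lemma}

\begin{proof}
Let $Z=F_0$, and choose $R\supseteq Z$ of size $m+1$. Up to the factor $t_{F_-}^{\pm1}$, the left side of~\eqref{eq:local} depends only on $c(F)=0$ and on $Z$. We may therefore assume that $k=0$ and $F_-=\emptyset$, and that $V$ is a basis of $\R^{m+1}$ indexed by $R$. The constructions of this section apply to this $V$ without change. The sheaf $\cA$ is supported on one closed simplex. There the factor $\Sym^j(P_0^*)$ is $\K$, and we omit it.

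We claim that
\begin{equation}\label{eq:simplex}
\int u^m=\Delta_R,\qquad\text{and}\qquad u=t_R\gamma\ \text{ in $H^0(V;N\cA)$ if $m$ is even.}
\end{equation}
For a face $G$ of the simplex, consider the larger complex
\[
\widehat E(G)=\Bigl[P_{m+1}\to\K u\oplus\K\hat v\oplus\bigoplus_{i\in G_0}\K\xi_i\Bigr],\qquad
\theta\mapsto\theta_{m+1}u+\theta(0)\hat v+\sum_{i\in G_0}\theta(t_i)\xi_i .
\]
Its maps $\rho$ fix $\theta$, $u$ and $\hat v$, and each $\xi_i$ is a global section that is zero where $i\notin G_0$. The inclusion $E\to\widehat E$ given by $\theta\mapsto p_{G_0}\theta$, $u\mapsto u$ and $v\mapsto t_{G_0}\hat v$ is a quasi-isomorphism, and is the identity on the chamber. So we may compute with $\widehat E$. For even $m$, we then have $\gamma=\hat v$. The boundaries of the global sections $p_R$ and $zp_{R\setminus\{i\}}$ give the following relations in $H^0$:
\[
u=t_R\hat v,\qquad u=t_i\,p_{R\setminus\{i\}}(t_i)\,\xi_i .
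\]

Number the elements of $R$ as $0,\dots,m$, and let $B=\{1,\dots,m\}$. Let $\ell_1,\dots,\ell_m\in P_{m-1}$ be the Lagrange basis for the nodes $t_1,\dots,t_m$, and put $\theta_i=z\ell_i/t_i$. Then $\partial\theta_i=\xi_i$ on every face with $G_0\subseteq B$. For $0\le j\le m$, let $G^j$ be the face with zero set $\{1,\dots,j\}$, and let $y_j$ be the cochain supported on $G^j$ with value
\[
\xi_1\cdots\xi_j\,\theta_{j+1}\cdots\theta_m ,
\]
where the products are shuffle products. For $j\geq1$, the cochain supported on $G^j$ with value $\xi_1\cdots\xi_{j-1}\theta_j\cdots\theta_m$ has total coboundary $y_j+y_{j-1}$. So $y_m$, which represents $\xi_1\cdots\xi_m$, is cohomologous to $y_0$. The trace of $y_0$ is the determinant of the coefficients of the $\ell_i/t_i$, which equals $1/(t_B\Delta_B)$. Hence
\[
\int u^m=\frac{\prod_{i\in B}t_i\,p_{R\setminus\{i\}}(t_i)}{t_B\Delta_B}=\Delta_B\prod_{i\in B}(t_0+t_i)=\Delta_R .
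\]
This proves~\eqref{eq:simplex}.

Now let $\alpha$ be a cocycle of $\cS'$ that represents $u^{a-1}$. Then $\int\alpha^2u\gamma$ equals $\Delta_R$ for odd $m$, and $\Delta_R/t_R$ for even $m$. The Vandermonde determinant $\Delta_R$ is the sum of all monomials whose exponents are a permutation of $0,\dots,m$. So in both cases, each monomial of the integral has exactly $b+1$ odd exponents, and every set of $b+1$ variables arises in this way. In particular, the coefficient of $t_Z$ is nonzero. By parts~1 and~3 of Lemma~\ref{lem:expand}, this coefficient is $\psi_{F,Z}(\alpha_F)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
For critical $F$, put $\psi_F=\psi_{F,F_-\cup F_0}\circ\kappa$. This form is nonzero by Lemmas~\ref{lem:connecting} and~\ref{lem:nonzero}. Let $|T|=k+b+1$. If $\psi_{F,T}\neq0$, then $F$ has depth at most $k$ and $T\subseteq F_-\cup F_0$. Since $|F_0|=b+1$, this forces $F$ to be critical with $F_-\cup F_0=T$. Therefore
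\[
\psi_T(\eta)=\sum_F\psi_{F,T}(\kappa\eta_F).
\]
Part~1 now follows from part~2 of Lemma~\ref{lem:expand}, as $\cS$ vanishes outside $\Pi^\circ$.

For part~2, let $\alpha=\kappa(\eta)$. By Lemma~\ref{lem:connecting}, $u\alpha=0$, and so $\int\alpha^2u\gamma=0$. The monomials $t_T$ are linearly independent over the squares in $\K$. By part~3 of Lemma~\ref{lem:expand}, $\psi_T(\eta)=0$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have determined the minimum number of halving partitions of an even number of points in every dimension. By~\eqref{eq:gale} and~\eqref{eq:count}, for $n\ge d+3$ the excess over the minimum is the dimension of a cohomology group of the Gale dual arrangement. It would be interesting to describe the point sets for which this group vanishes.

Lemma~\ref{lem:local} holds for every splitting $m=a+b$. Only Section~\ref{sec:square} needs $a$ and $b$ to be balanced, because the integral exists in bidegree $(m,m)$ alone. A version of Theorem~\ref{thm:vanishing} for $a<b$ would be the natural route to odd $n$ and to $(\le k)$-sets for smaller $k$. For a single polytope, one reduces to the balanced case by passing to facets. We do not know such a reduction at positive depth.

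One can also ask for the minimum number of halving hyperplanes spanned by the points. By Gale duality, this is a higher-dimensional form of the Harary--Hill problem for geodesic drawings; compare~\cite{HNS}. Theorem~\ref{thm:main} does not decide it.

\end{document}
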